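\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\PD}{\textup{PD}}

\numberwithin{equation}{section}

\begin{document}

\title{The Poisson--Dirichlet law for $n-p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

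\begin{abstract}
Draw a prime $p<n$ with probability proportional to $\theta^{\omega(n-p)}$. For $\theta=2$, Gorodetsky and Grimmelt showed that $\PD(2)$ is the only Poisson--Dirichlet law which the large prime factors of $n-p$ could follow. We prove convergence to $\PD(\theta)$ for every $\theta>0$, with no exceptional $n$. This follows from a much stronger statement. If the prime factors in a window $(z,y]$ of small primes are recorded only approximately, then the entire factorization of $n-p$ is at total variation distance $u^{-\theta+o(1)}$ from that of a random integer with the right local densities, where $u=\log y/\log z$. The proof uses the matrix Chernoff inequality and the recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}
\maketitle

\section{Introduction and motivation}
Write $\omega(m)$ for the number of distinct primes dividing $m$. For $m>1$ list the prime factors with multiplicity as $p_1(m)\ge p_2(m)\ge\ldots$, pad the list with ones, and put $V(m)=(\log p_i(m)/\log m)_{i\ge1}$. Fix $\theta>0$, and let $X_n$ take the value $m\in\{1,\ldots,n-2\}$ with probability proportional to
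\[ w_X(m)=\theta^{\omega(m)}\one_{n-m\textup{ is prime}}.\]
For $\theta=2$, Elliott and Halberstam \cite{EH} found that the total weight is asymptotic to $\phi(n)$, and Gorodetsky and Grimmelt \cite{GG} proved Elliott's conjecture that $\omega(X_n)$ is asymptotically normal. They also showed that \emph{if} $V(X_n)$ converges to a Poisson--Dirichlet law, then its parameter is $2$. Convergence was left open. It depends on prime factors as large as $n^{1-o(1)}$, far beyond the Bombieri--Vinogradov range. We prove it for all $\theta$.

\begin{theorem}\label{thm:PD}
For every $\theta>0$, $V(X_n)$ tends in distribution to $\PD(\theta)$ as $n\to\infty$.
\end{theorem}

The guiding principle of \cite{GG} is that $n-p$ should factor like a random integer. Our main theorem makes this precise and determines how far it is true. Put
\[ \Sing_n(m)=\one_{(m,n)=1}\prod_{p\mid mn}\Big(1-\frac1p\Big)^{-1}\prod_{p\nmid mn}\Big(1-\frac1{(p-1)^2}\Big),\qquad w_Y(m)=\theta^{\omega(m)}\frac{\Sing_n(m)}{\log(n-m)},\]
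and let $Y_n$ take the value $m\in\{1,\ldots,n-2\}$ with probability proportional to $w_Y(m)$. Thus $Y_n$ retains only the local densities of the primes. Given $y>z\ge3$, the \emph{blurred factorization} $\cB_{z,y}(m)$ is the pair consisting of
\begin{itemize}
\item the largest divisor of $m$ having no prime factor in $(z,y]$, and
\item the multiset of the integers $\lfloor\log\log p\rfloor$, as $p$ runs with multiplicity over the prime factors of $m$ in $(z,y]$.
\end{itemize}
Every prime factor outside the window is therefore recorded exactly.

\begin{theorem}\label{thm:TV}
Fix $\theta>0$ and $0<\varepsilon<1/2$. There is $C>0$ such that the following holds for all large $n$. Suppose $z\ge\log n$ and $z^3\le y\le\exp((\log n)^{1/2-\varepsilon})$, and let $u=\log y/\log z$. Then
\begin{equation}\label{eq:TV}
u^{-\theta}\ll d_{\textup{TV}}\big(\cB_{z,y}(X_n),\cB_{z,y}(Y_n)\big)\ll u^{-\theta}(\log u)^C.
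\end{equation}
Moreover $\sum_m w_X(m)=(1+O(u^{-\theta}(\log u)^C))\sum_m w_Y(m)$.
\end{theorem}

Take for instance $z=\log n$ and $y=(\log n)^u$, with $u\to\infty$ arbitrarily slowly. Then $X_n$ and $Y_n$ can be coupled so that, with probability $1-o(1)$, they have the very same prime factors outside $(\log n,(\log n)^u]$ and equally many inside. The lower bound in \eqref{eq:TV} comes from the integers with no prime factor in the window, for which nothing is blurred. The upper bound will be deduced from the following bilinear estimate, in which $\tau$ is the divisor function.

\begin{proposition}\label{prop:bil}
Fix $B\ge1$ and $0<\varepsilon<1/2$, and let $K$ be a fixed integer, sufficiently large in terms of $B$ and $\varepsilon$. Suppose $A^{1000}\le P\le\exp((\log n)^{1/2-\varepsilon})$. Let $\cA\subseteq(A,2A]$ be a set of products of $K$ distinct primes exceeding $(\log n)^K$, and let $\cQ$ be the set of primes in a subinterval of $(P,2P]$. If $|\gamma(k)|\le\tau(k)^B$ and $t\le n-1$, then
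\begin{equation}\label{eq:bil}
\sum_{a\in\cA}\sum_{q\in\cQ}\sum_{k\le t/(aq)}\gamma(k)\big(\Lambda(n-aqk)-\Sing_n(aqk)\big)\ll\frac{n}{(\log n)^B}.
\end{equation}
\end{proposition}

We record three consequences. The first extends the formula of Elliott and Halberstam to all $\theta$. The second shows that every large integer $n$ is the sum of a prime and an $n^{\varepsilon}$-smooth number. Let $\rho$ be the Dickman function, $\lambda$ the Liouville function, and
\[ c_n=\frac1{\Gamma(\theta)}\prod_p\Big(1-\frac1p\Big)^{\theta-1}\Big(1+\one_{p\nmid n}\frac{\theta-1}{p-1}\Big)\asymp\Big(\frac{\phi(n)}n\Big)^{\theta-1}.\]

\begin{cor}\label{cor:main}
Fix $\theta,\varepsilon>0$ and $v\ge1$. As $n\to\infty$,
\[ \sum_{p<n}\theta^{\omega(n-p)}\sim c_n\,n(\log n)^{\theta-2},\qquad \sum_{\substack{p<n\\ p_1(n-p)\le n^{1/v}}}1\sim\rho(v)\frac n{\log n},\qquad \sum_{p<n}\lambda(n-p)\ll\frac{n}{(\log n)^{3/2-\varepsilon}}.\]
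\end{cor}

For a \emph{fixed} shift much is now known. Ford \cite{Ford} gave a Kubilius model for the small prime factors of $p+h$. OpenAI \cite{OAIgraph,OAIPD} proved the $\PD(1)$ law for $p-1$, building on the divisibility graphs of Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pilatte}. The method was applied to $\mu(p+2)$ by L\"u, Wang and Wu \cite{LWW} and Lichtman \cite{Lichtman}, to higher divisor functions by Hu, L\"u, Wang and Wu \cite{HLWW}, and to general multiplicative functions by Hughes \cite{Hughes}. The closest result to Proposition~\ref{prop:bil} is its fixed-shift analogue \cite[Thm.~12 and \S10]{Hughes}. In the problem of \cite{EH,GG}, by contrast, the shift is as large as the primes. It is remarked without proof in \cite{LWW} that a zero-free half-plane should permit such shifts for the M\"obius function, and Walsh \cite{Walsh} suggests the range $|h|\le x^{1-\varepsilon}$ for divisor correlations of length $x$.

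Two ideas are taken from \cite{OAIgraph,OAIPD,LWW}. One is to pass by Cauchy--Schwarz to a determinant equation, viewed as a graph on integer vectors. The other is to raise the degree of this graph by dilating with auxiliary primes. From there we argue differently. We split the graph according to sublattices of $\ZZ^2$ of index $n$. We also make one prime $q$ much larger than all the others. This turns each piece of the graph into a random submatrix of a matrix which the circle method can handle, and the matrix Chernoff inequality then replaces the combinatorics of closed walks.

Characters modulo $n$ enter the problem because $\chi(n-p)=\chi(-p)$. To treat them we rely on one recent result, the main theorem of the preprint \cite{OAIQRH}: \emph{no Dirichlet $L$-function has a zero with real part greater than $7/8$.} By the arguments familiar under the Riemann Hypothesis \cite[Ch.~13]{MV}, it implies that for $\chi$ modulo $r$, $x\ge1$ and $\delta>0$,
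\begin{equation}\label{eq:QRH}
\sum_{p\le x}\chi(p)\ll x^{9/10}(\log 2r)^2\quad(\chi\text{ nonprincipal}),\qquad \sum_{m\le x}\mu(m)\chi(m)\ll_\delta x^{9/10}r^{\delta}\quad(\text{all }\chi).
\end{equation}
No result of the other recent papers cited above is assumed.

In \S\ref{sec:PD} we deduce Theorem~\ref{thm:PD} and Corollary~\ref{cor:main} from Theorem~\ref{thm:TV}, and in \S\ref{sec:reduc} we deduce Theorem~\ref{thm:TV} from Proposition~\ref{prop:bil}. In \S\ref{sec:bil} Vaughan's identity reduces that proposition to a variance estimate. The latter is proved in \S\ref{sec:var}, apart from a random matrix bound which occupies \S\ref{sec:matrix}. Throughout, $n$ is large, $L=\log n$ and $e(x)=e^{2\pi ix}$. Implied constants may depend on $\theta,\varepsilon,B,K$, but the exponent in $L^{O(1)}$ never depends on $K$. We use $\sum_{m\le x}\tau(m)^j\ll x(\log 2x)^{O_j(1)}$ without comment.

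\section{Proof of Theorem~\ref{thm:PD} and Corollary~\ref{cor:main}}\label{sec:PD}
Put $g(m)=\theta^{\omega(m)}\Sing_n(m)$ and $Z=\sum_m w_Y(m)$.

\begin{lem}\label{lem:mean}
Fix $\delta>0$. Uniformly for $n^\delta\le t\le n$ we have $\sum_{m\le t}g(m)\sim c_n\,t(\log t)^{\theta-1}$.
\end{lem}
\begin{proof}
Write $\sum_m g(m)m^{-s}=\zeta(s)^\theta\sum_d h(d)d^{-s}$. The Euler factor of the last series is
\[ \frac{p}{p-1}(1-p^{-s})^\theta\quad(p\mid n),\qquad \Big(1-\frac1{(p-1)^2}+\frac{\theta p}{(p-1)(p^s-1)}\Big)(1-p^{-s})^\theta\quad(p\nmid n).\]
Hence $\sum_d h(d)/d=\Gamma(\theta)c_n$, and for $\sigma=1-1/\log L$,
\begin{equation}\label{eq:h}
\sum_d|h(d)|d^{-\sigma}\ll\prod_{p\mid n}\big(1+O(p^{-\sigma})\big)\ll(\log L)^{O(1)}.
\end{equation}
The coefficients of $\zeta^\theta$ up to $x\ge2$ sum to $x(\log x)^{\theta-1}(1/\Gamma(\theta)+O(1/\log x))$ \cite[Thm.~7.17]{MV}. We apply this with $x=t/d$ for $d\le e^{\sqrt L}$ and discard larger $d$ by \eqref{eq:h}. The result is $t(\log t)^{\theta-1}(c_n+O(L^{-1/3}))$, and $c_n\gg(\log L)^{-\theta}$.
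\end{proof}

We have $\Sing_n(m)\ll\log L$ for $m\le n$. By Cauchy--Schwarz, the integers $m>n-ne^{-\sqrt L}$ therefore contribute $O(ne^{-\sqrt L/3})$ to the sums of $g$ and $w_Y$. For the others $\log(n-m)\sim L$. Consequently
\begin{equation}\label{eq:Z}
Z\sim c_n\,nL^{\theta-2}\asymp\frac nL\Big(\frac{\phi(n)L}{n}\Big)^{\theta-1},
\end{equation}
and replacing the weight $w_Y$ by $g$ changes the law of $Y_n$ by $o(1)$ in total variation.

We first show that $V(Y_n)$ tends to $\PD(\theta)$, by the method of Donnelly and Grimmett \cite{DG}. Draw the prime factors of $Y_n$ without replacement, each with probability proportional to its logarithm. Fix $k$ and a compact box inside $\{t_i>0,\ t_1+\ldots+t_k<1\}$. Consider primes $q_i=n^{t_i}$ with $(t_1,\ldots,t_k)$ in the box. Integers divisible by some $q_i^2$, and primes $q_i$ dividing $n$, contribute $o(1)$ in total. Otherwise $g(q_1\cdots q_km)=(\theta^k+o(1))g(m)$. By Lemma~\ref{lem:mean} we may assume $Y_n>n/L$, and the probability that the first $k$ draws are $q_1,\ldots,q_k$ is then
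\[ (1+o(1))\frac{\theta^k(1-t_1-\ldots-t_k)^{\theta-1}}{q_1\cdots q_k}\prod_{i=1}^k\frac{t_i}{1-t_1-\ldots-t_{i-1}}.\]
By Mertens' theorem the exponents of the first $k$ draws have the limiting density
\[ \theta^k(1-t_1-\ldots-t_k)^{\theta-1}\prod_{i=1}^k(1-t_1-\ldots-t_{i-1})^{-1}.\]
This is the probability density of the first $k$ pieces in stick-breaking with $\textup{Beta}(1,\theta)$ proportions. The ranked pieces have law $\PD(\theta)$, and ranking is continuous on the infinite simplex \cite[\S4]{Billingsley}. So $V(Y_n)$ tends to $\PD(\theta)$.

Now apply Theorem~\ref{thm:TV} with $z=L$ and $y=\exp(L^{1/3})$. With \eqref{eq:Z} it gives the first claim of Corollary~\ref{cor:main}. As the weights are at most $n^{o(1)}$, both $\log X_n/L$ and $\log Y_n/L$ tend to $1$ in probability. By \eqref{eq:TV} there is a coupling in which $X_n$ and $Y_n$ have the same prime factors above $y$ with probability $1-o(1)$. Each coordinate of $V(X_n)-V(Y_n)$ then tends to $0$ in probability. This proves Theorem~\ref{thm:PD}, and the case $\theta=1$ gives the second claim of the corollary.

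For the third claim take $\theta=1$, $z=L$ and $y=\exp(L^{1/2-\varepsilon/2})$, with $\varepsilon$ small. Since $\lambda(m)$ is a function of $\cB_{z,y}(m)$, we get $\EE\lambda(X_n)=\EE\lambda(Y_n)+O(L^{-1/2+\varepsilon})$. We have $\lambda\Sing_n=\mu*h$ for a function $h$ which again satisfies \eqref{eq:h}. The prime number theorem and partial summation give $\EE\lambda(Y_n)\ll1/L$, as required.

\section{Reduction}\label{sec:reduc}
In this section Theorem~\ref{thm:TV} is deduced from Proposition~\ref{prop:bil}. For a set of primes $\cP$ we write $(m,\cP)=1$ if no prime of $\cP$ divides $m$.

\begin{lem}\label{lem:sieve}
For every set $\cP$ of primes in $(L,\exp(\sqrt L)]$,
\[ \sum_{(m,\cP)=1}w_X(m)\ll Z\exp\Big(-\theta\sum_{p\in\cP}\frac1p\Big)\asymp\sum_{(m,\cP)=1}w_Y(m).\]
\end{lem}
\begin{proof}
We use the following case of a theorem of Pollack \cite[Thm.~1.1]{Pollack}. Let $f\ge0$ be multiplicative and bounded on prime powers. For each $p\le n$ remove $\nu(p)\le1$ nonzero residue classes modulo $p$. Then the sum of $f$ over the remaining integers up to $n$ is
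\[ \ll\frac nL\exp\Big(\sum_{p\le n}\frac{f(p)-\nu(p)}p\Big).\]
For $w_X$ take $f(m)=\theta^{\omega(m)}\one_{(m,n)=1}\one_{(m,\cP)=1}$, and remove the class of $n$ modulo each $p\le\sqrt n$ with $p\nmid n$. This misses only the $m$ for which the prime $n-m$ is at most $\sqrt n$ or divides $n$, and they contribute $n^{1/2+o(1)}$. For $w_Y$ use $\Sing_n(m)\le mn/(\phi(m)\phi(n))$, and apply the theorem to $f(m)m/\phi(m)$ with $\nu=0$. Both upper bounds follow from \eqref{eq:Z}, since $\sum_{p\mid n,\,p>L}1/p\ll1$.

For the lower bound let $\delta>0$ be small in terms of $\theta$. Let $d$ run over squarefree products of odd primes up to $n^\delta$ that neither divide $n$ nor lie in $\cP$. Under the weight $\theta^{\omega(d)}/d$ the mean of $\log d$ is at most $L/6$. So by Markov's inequality
\[ \sum_{d\le n^{1/3}}\frac{\theta^{\omega(d)}}d\ge\frac12\sum_d\frac{\theta^{\omega(d)}}d\gg\Big(\frac{\phi(n)L}n\Big)^\theta\exp\Big(-\theta\sum_{p\in\cP}\frac1p\Big).\]
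For each $d\le n^{1/3}$ there are $\gg n/(dL)$ primes $p\nmid n$ in $(\sqrt n,n/(4d)]$. Put $m=dp$ if $n$ is even and $m=2dp$ if $n$ is odd. These $m$ are distinct, and $w_Y(m)\gg\theta^{\omega(d)}n/(\phi(n)L)$. Summing gives the claim.
\end{proof}

We begin with the lower bound in \eqref{eq:TV}. Let $\cP$ be the set of all primes in $(z,y]$, and consider the event that $(m,\cP)=1$ and $n-m$ is composite. It is determined by $\cB_{z,y}(m)$, and it never occurs for $X_n$. Lemma~\ref{lem:sieve} gives $\PP((Y_n,\cP)=1)\gg u^{-\theta}$. If $n-m$ is a prime exceeding $\sqrt n$ then $w_Y(m)\ll w_X(m)(\log L)/L$. So, again by the lemma, prime values of $n-Y_n$ account for only $o(u^{-\theta})$ of this probability. The lower bound follows.

The other two assertions of Theorem~\ref{thm:TV} follow if we show that
\begin{equation}\label{eq:goal}
\sum_mF(m)\big(w_X(m)-w_Y(m)\big)\ll Zu^{-\theta}(\log u)^C
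\end{equation}
whenever $|F|\le1$ and $F(m)$ depends only on $\cB_{z,y}(m)$. Take $B\ge6$ with $2^B\ge\theta$, and let $K$ be large. If $u\le3K$ then \eqref{eq:goal} follows from Lemma~\ref{lem:sieve} with $\cP$ empty. Otherwise replace $z$ by $\max(z,L^K)$. This enlarges the class of functions $F$ and decreases $u$ by a factor of at most $K$. So we may assume $z\ge L^K$.

Split the primes of $(z,y]$ into $O(\log u)$ \emph{blocks} according to the value of $\lfloor\log\log p\rfloor$. Each block has $\sum1/p\ll1$. Let $j_1\le\ldots\le j_r$ be the multiset in $\cB_{z,y}(m)$, and fix an integer $G$ with $e^{G-1}\ge2000K$. Call $m$ \emph{good} if $r>K$ and $j_r\ge j_K+G$. If $m$ is not good, its prime factors in $(z,y]$ lie in at most $K+G$ blocks. We sum over the choice of these blocks and apply Lemma~\ref{lem:sieve} to the union of the others. This shows that such $m$ contribute $O(Zu^{-\theta}(\log u)^{K+G})$ to \eqref{eq:goal}.

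The good $m$ are handled by a decomposition similar to \cite[Lemma~14]{Hughes}. Define the \emph{type} of a good $m$ to be $\mathbf j=(j_1,\ldots,j_K,j_r)$. There are $O(L)$ types. Fix one. Let $a$ run over the products of $K$ distinct primes from the blocks $j_1,\ldots,j_K$, and let $q$ run over the block $j_r$. Then $q\ge a^{2000}$. Put
\[ N(m)=\prod_j\binom{\Omega_j(m)}{e_j},\]
where $\Omega_j(m)$ counts the prime factors of $m$ in block $j$ with multiplicity, and $e_j$ is the multiplicity of $j$ in $\mathbf j$. For given $k$, the value $\cB_{z,y}(aqk)$ does not depend on $a$ or $q$. Hence neither does
\[ \gamma(k)=\theta^{K+1+\omega(k)}\frac{F(aqk)}{N(aqk)}\one_{aqk\textup{ is good of type }\mathbf j},\]
and $\gamma(k)\ll\tau(k)^B$. If $m$ is not divisible by the square of a prime exceeding $z$, it has exactly $N(m)$ representations as $aqk$, so that
\[ \sum_{aqk=m}\gamma(k)=\theta^{\omega(m)}F(m)\one_{m\textup{ is good of type }\mathbf j}.\]
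There are $O(n/z)$ other $m$, and for them both sides are $O(\tau(m)^{B+2})$. By Cauchy--Schwarz they contribute $nL^{O(1)-K/2}$.

We now split $a$ and $q$ into $O(L^2)$ dyadic ranges and apply Proposition~\ref{prop:bil}. The weight $1/\log(n-m)$ is inserted by partial summation, and proper prime powers $n-m$ contribute $n^{1/2+o(1)}$. In total the good $m$ contribute $O(nL^{-3})$ to \eqref{eq:goal}. This is $O(Zu^{-\theta})$ by \eqref{eq:Z}, since $u\le L$. Theorem~\ref{thm:TV} follows.

\section{Proof of Proposition~\ref{prop:bil}}\label{sec:bil}
If $(aqk,n)>1$, the summand in \eqref{eq:bil} vanishes unless $n-aqk$ is a power of a prime dividing $n$. These terms contribute $n^{o(1)}$. From now on we delete from $\cA$, from $\cQ$ and from the support of $\gamma$ all integers not coprime to $n$. We may assume that $\cA$ is not empty, so that
\begin{equation}\label{eq:sizes}
L^K\le A\le P^{1/1000}.
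\end{equation}
Put $Q=AP$ and $c(m)=\sum_{aqk=m}\gamma(k)$, so $|c(m)|\le\tau(m)^{B+2}$. Let $U=n^{1/10}$. Vaughan's identity \cite[Ch.~24]{Davenport} reads $\Lambda=\Lambda\one_{[1,U]}+\Lambda_1+\Lambda_2$, where
\[ \Lambda_1(x)=\sum_{\substack{d\mid x\\ d\le U}}\mu(d)\log\frac xd-\sum_{\substack{de\mid x\\ d,e\le U}}\mu(d)\Lambda(e),\qquad \Lambda_2(x)=\sum_{\substack{x=ds\\ d,s>U}}\mu(d)\sum_{\substack{e\mid s\\ e>U}}\Lambda(e).\]
The term $\Lambda\one_{[1,U]}$ is negligible. The next lemma is proved at the end of this section, and the proposition after it in \S\ref{sec:var}.

\begin{lem}\label{lem:typeI}
For $t\le n-1$ we have $\sum_{m\le t}c(m)(\Lambda_1(n-m)-\Sing_n(m))\ll nP^{-1/100}L^{O(1)}$.
\end{lem}

\begin{proposition}\label{prop:var}
Let $U\le M\le\sqrt n$ and $S=n/M$. Let $\alpha,\beta$ take values in $[-1,1]$ and be supported on the integers coprime to $n$ in $(M,2M]$ and $[1,S]$ respectively. Suppose that $f=\alpha*\beta$ satisfies
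\begin{equation}\label{eq:hyp}
\sum_{x\le t,\ x\equiv x_0\bmod r}f(x)\ll n^{199/200}
\end{equation}
for all $t$, $x_0$ and $r\le P$. Then, with $f(x)=0$ for $x\le0$,
\[ W:=\sum_{k\in\ZZ}\Big(\sum_{a\in\cA}\sum_{q\in\cQ}f(n-aqk)\Big)^2\ll QnL^{3-\varepsilon K/4}.\]
\end{proposition}

Granting these, it remains to bound $\sum_{m\le t}c(m)\Lambda_2(n-m)$. Only $d,s$ coprime to $n$ occur. Cut their ranges into intervals $(x,(1+\delta)x]$ with $\delta=L^{-B'}$, and keep the boxes that lie entirely in the region $n-t\le ds\le n$. The omitted terms involve $O(\delta n)$ values of $ds$, so by H\"older's inequality they contribute $\delta^{1/2}nL^{O(1)}$. This is acceptable for a suitable $B'$ depending only on $B$.

After division by $L$, each remaining box gives a function $f$ as in Proposition~\ref{prop:var}, with $\alpha$ attached to the shorter variable. To check \eqref{eq:hyp}, note that \eqref{eq:QRH} implies
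\[ \sum_{d\le x,\ d\equiv d_0\bmod r,\ (d,n)=1}\mu(d)\ll x^{9/10}n^{1/1000}\qquad(r\le n),\]
on extracting the factor $(d_0,r)$ from $d$ and using characters. We apply this for each $s$ and recall that $d>n^{1/10}$. By Cauchy--Schwarz in $k\le n/Q$, the $O(L^2/\delta^2)$ boxes contribute
\[ \ll L^{O(1)}\big((n/Q)\cdot QnL^{3-\varepsilon K/4}\big)^{1/2}=nL^{O(1)-\varepsilon K/8}.\]
For large $K$ this proves Proposition~\ref{prop:bil}.

\subsection{Proof of Lemma~\ref{lem:typeI}}
We first claim that
\begin{equation}\label{eq:BV}
\sum_{d\le U^2}\max_{t\le n}\Big|\sum_{m\le t}c(m)\Big(\one_{d\mid n-m}-\frac{\one_{(d,mn)=1}}{\phi(d)}\Big)\Big|\ll nP^{-1/100}L^{O(1)}.
\end{equation}
The terms with $(d,n)>1$ vanish. On passing to primitive characters, the left-hand side is at most
\[ \sum_{e\le U^2}\frac1{\phi(e)}\sum_{1<r\le U^2}\frac1{\phi(r)}\sum_{\substack{\chi\bmod r\\ \text{primitive}}}\max_{t\le n}\Big|\sum_{m\le t,\ (m,e)=1}c(m)\chi(m)\Big|.\]
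The innermost sum is bilinear in $q\le2P$ and $ak\le n/P$. For $r\le P^{1/100}$ we sum over $q$ by \eqref{eq:QRH}, and find that it is $\ll nP^{-1/10}L^{O(1)}$. For a dyadic range $r\asymp r_0$ with $r_0\ge P^{1/100}$, the maximal bilinear form of the large sieve \cite[Ch.~28]{Davenport} bounds the sum over $r$ by
\[ r_0^{-1}(\sqrt P+r_0)(\sqrt{n/P}+r_0)\sqrt n\,L^{O(1)}\ll n(r_0^{-1}+P^{-1/2})L^{O(1)}.\]
This proves \eqref{eq:BV}. By partial summation we may now replace $\Lambda_1(n-m)$ by
\begin{equation}\label{eq:mainterm}
\sum_{d\le U}\frac{\psi_1(d)}d\log\frac{n-m}d-\sum_{\substack{e\le U\\(e,mn)=1}}\frac{\Lambda(e)}{\phi(e)}\sum_{d\le U}\frac{\psi_e(d)}d,\qquad \psi_e(d):=\mu(d)\one_{(d,mn)=1}\frac{d\phi(e)}{\phi(de)}.
\end{equation}
We have $\psi_e=\mu*h_e$ with $h_e$ multiplicative. For $j\ge1$, the value $h_e(p^j)$ is $1$ if $p\mid mn$, is $0$ if $p\mid e$, and is $-1/(p-1)$ otherwise. Thus $\sum_d|h_e(d)|d^{-1/2}\le n^{o(1)}$, and $\sum_dh_1(d)/d=\Sing_n(m)$ when $(m,n)=1$. By \eqref{eq:QRH}, for all $x>0$,
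\[ \sum_{d\le x}\frac{\mu(d)}d\ll x^{-1/20},\qquad\sum_{d\le x}\frac{\mu(d)\log d}d=-1+O(x^{-1/20}).\]
Hence \eqref{eq:mainterm} equals $\Sing_n(m)+O(U^{-1/20}n^{o(1)})$, and the lemma follows.

\section{Proof of Proposition~\ref{prop:var}}\label{sec:var}
We call $\ell=aq$ a \emph{label}. It lies in $(Q,4Q]$ and determines $a$ and $q$. Expand the square in $W$. There are $O(Q^2L^{-K})$ pairs of labels with a common factor, since all their prime factors exceed $L^K$. Each such pair contributes $O(nL^3/Q)$, by Cauchy--Schwarz and Shiu's bound \cite{Shiu} for $\tau^2$ in progressions. This is acceptable.

For coprime labels $\ell,\ell'$, an integer $k$ with
\begin{equation}\label{eq:k}
n-ms'=\ell'k,\qquad n-m's=\ell k
\end{equation}
exists if and only if $\ell ms'-\ell'm's=n(\ell-\ell')$. A \emph{vertex} is a quadruple $v=(a,q,m,s)$ with $a\in\cA$, $q\in\cQ$, $M<m\le2M$, $1\le s\le S$ and $(ms,n)=1$. Put $F(v)=\alpha(m)\beta(s)$. Two vertices $v,v'$ are \emph{linked} if $(\ell,\ell')=1$ and
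\[ j:=(\ell ms'-\ell'm's)/n\]
is an integer. Note that $|j|\le8Q$. We have to bound
\[ W_0=\sum_{v,v'\text{ linked}}F(v)F(v')\one_{j=\ell-\ell'}.\]

Let $R=P^{1/100}$. Let $\mathfrak M\subseteq\RR/\ZZ$ be the set of points within $R/Q$ of a rational with denominator at most $R$, and let $\mathfrak m$ be its complement. For $t\in\ZZ$ we have $\one_{t=0}=\kappa_0(t)+\kappa(t)$, where
\[ \kappa_0(t)=\int_{\mathfrak M}e(\xi t)\,d\xi,\qquad\kappa(t)=\int_{\mathfrak m}e(\xi t)\,d\xi.\]
Both functions are real and even, $|\kappa|\le1$, and $|\kappa_0|\le|\mathfrak M|\le2R^3/Q$.

Call a triple $(q,m,s)$, and any vertex containing it, \emph{degenerate} if there is a nonzero $(x_1,x_2)\in\ZZ^2$ with
\begin{equation}\label{eq:deg}
x_1s\equiv x_2qm\bmod n,\qquad|x_1|\le P^{1/4}M,\qquad|x_2|\le P^{-3/4}S.
\end{equation}
Then $W_0=W_1+W_2+W_3$. Here $W_1$ is the sum of $F(v)F(v')\kappa_0(j-\ell+\ell')$ over all linked pairs. The terms $W_2$ and $W_3$ are the sums of $F(v)F(v')\kappa(j-\ell+\ell')$ over the linked pairs with, and without, a degenerate vertex. In view of \eqref{eq:sizes}, Proposition~\ref{prop:var} is a consequence of three lemmas.

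\begin{lem}\label{lem:W1}
We have $W_1\ll QnP^{-1/20}$.
\end{lem}
\begin{lem}\label{lem:W2}
We have $W_2\ll QnP^{-1/5}$.
\end{lem}
\begin{lem}\label{lem:W3}
We have $W_3\ll QnL^{3-\varepsilon K/4}$.
\end{lem}

\subsection{Proof of Lemma~\ref{lem:W1}}
With $x=ms'$ and $x'=m's$,
\[ W_1=\int_{\mathfrak M}\sum_{(a,a')=1}\ \sum_{q\ne q'}\ \sum_{\ell x\equiv\ell'x'\bmod n}f(x)f(x')e(\xi(j-\ell+\ell'))\,d\xi,\qquad j=\frac{\ell x-\ell'x'}n.\]
The function $f$ is supported on $[1,2n]$ and $\sum f(x)^2\ll nL^3$. So restoring the terms $q=q'$ costs $O(R^3AnL^3)$.

Fix $a,a'$ and $\xi=b/r+\eta$, with $r\le R$ and $|\eta|\le R/Q$. We remove the factor $e(\eta\ell(x/n-1)-\eta\ell'(x'/n-1))$ by partial summation in $q,q',x,x'$. This loses $O(R^4)$ and restricts these variables to intervals. We then fix $q,q',x,x'$ and $j$ modulo $r$, losing $R^5$. The remaining phase is constant, and the condition of summation becomes
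\[ \ell x-\ell'x'\equiv nj_0\bmod nr\]
for a fixed $j_0$. Write $r=r_1r_2$ with $r_1\mid n^\infty$ and $(r_2,n)=1$. Modulo $r_2$ the condition is decided by the fixed classes. Modulo $nr_1$ it reads $\ell x\equiv\ell'x'(1+nj_0\overline{\ell'x'})$, and the bracket depends only on $\ell'x'$ modulo $r_1$. So the condition says that $qx\,\overline{q'x'}$ is a fixed unit modulo $nr_1$. By orthogonality our sum is at most
\[ \frac1{\phi(nr_1)}\sum_{\chi\bmod nr_1}\Big|\sum_q\chi(q)\sum_{q'}\overline\chi(q')\sum_xf(x)\chi(x)\sum_{x'}f(x')\overline\chi(x')\Big|,\]
where each variable is restricted to an interval and a class modulo $r$.

Suppose the conductor of $\chi$ does not divide $r$. Then every twist of $\chi$ by a character modulo $r$ is nonprincipal, and both prime sums are $O(P^{9/10}L^2)$ by \eqref{eq:QRH}. By Cauchy--Schwarz and Parseval, these characters contribute $O(P^{9/5}nL^7)$. There are at most $r$ other characters. For them $\chi(x)$ is constant on the integers coprime to $n$ in a class modulo $r$, so by \eqref{eq:hyp} they contribute $O(rP^2n^{199/100}/\phi(n))=O(n)$. Altogether
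\[ W_1\ll\frac{R^3}Q\cdot A^2\cdot R^9\cdot P^{9/5}nL^7=QnP^{-2/25}L^7,\]
which suffices by \eqref{eq:sizes}.

\subsection{Proof of Lemma~\ref{lem:W2}}
In \eqref{eq:deg} we have $|x_1|,|x_2|<n$, so neither can vanish. Moreover $x_1s-x_2qm=ni$ with $i\ll P^{1/4}$, and both products are $O(P^{1/4}n)$. For each $i$, Cauchy--Schwarz and the second moments of $\tau$ and $\tau_3$ bound the number of solutions by $O(P^{1/4}nL^6)$. So there are
\begin{equation}\label{eq:degcount}
O(AP^{1/2}nL^6)
\end{equation}
degenerate vertices. We use $|\kappa(t)|\le\one_{t=0}+2R^3/Q$ and treat the two terms separately.

For the second term, consider first all linked pairs with $j=0$. They have $ms'=\ell't$ and $m's=\ell t$ with $t\le2n/Q$, so there are $O(QnL^3)$ of them. Next fix a vertex $v$ and put $d=(\ell m,s)$. Since $(d,n)=1$ we have $d\mid j$, which leaves $O(Q/d)$ nonzero values of $j$. Each determines $\ell'm'$ modulo $\ell m/d$, and so gives $O(d)$ pairs $(\ell'm',s')$. Each such pair comes from $O(AL)$ vertices. Thus $v$ is linked to $O(QAL)$ vertices with $j\ne0$. By \eqref{eq:degcount}, the second term contributes $O(R^3A^2P^{1/2}nL^7)$.

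For the first term fix a degenerate $v$ and a solution of \eqref{eq:deg}. We count the $v'$ linked to $v$ with $j=\ell-\ell'$. For a given label $\ell'$, the number $d=(\ell m,\ell's)$ must divide $\ell-\ell'\ne0$. Then $m'$ is determined modulo $\ell m/d\gg M$. So each label gives $O(1)$ vertices, and it suffices to count labels.

As $v$ and $v'$ are linked, \eqref{eq:deg} gives $ax_1s'-\ell'm'x_2=ni$ for an integer $i\ll AP^{1/4}$. Multiplying by $m$ and using \eqref{eq:k}, we find
\[ n(ax_1-im)=\ell'(ax_1k+mm'x_2).\]
Hence $\ell'\mid ax_1-im$. For each $i$ with $ax_1\ne im$ this leaves $O(AL)$ labels. Suppose instead that $ax_1=im$. Then $i\ne0$ is determined and $ik+m'x_2=0$. With \eqref{eq:k} this gives $m'(is-\ell x_2)=in$, which determines $m'$ and then $k$. Finally $\ell'k\equiv n\bmod m$ determines $\ell'$, because $(m,n)=1$ and $m>4Q$.

So there are $O(A^2P^{1/4}L)$ vertices $v'$. By \eqref{eq:degcount} the first term contributes $O(A^3P^{3/4}nL^7)$. The lemma follows from \eqref{eq:sizes}.

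\subsection{Proof of Lemma~\ref{lem:W3}}
Linked vertices have $q\ne q'$. By averaging over all partitions $\cQ=\cQ_1\sqcup\cQ_2$, we may fix a partition and impose $q\in\cQ_1$, $q'\in\cQ_2$ in $W_3$, at the cost of a factor $4$.

\emph{Dilations.} Let $J=\lfloor L^{\varepsilon/2}\rfloor$, and let $\cP$ be the set of primes dividing some element of $\cA$. Let $h_i$ be the sum of $1/D$ over the integers $D$ that are products of $i$ primes of $\cP$, repetitions allowed. Writing $v_p$ for the $p$-adic valuation, we have for $i\le J+K$
\[ (i+1)h_{i+1}=\sum_D\sum_{p\in\cP}\frac{v_p(D)+1}{Dp}\le h_i\Big(\frac i{L^K}+\sum_{p\in\cP}\frac1p\Big)\le h_i\log L.\]
So $h_{J+K}\le h_J((\log L)/J)^K$. By the pigeonhole principle there is $D_0$ such that the set $\cD$ of products of $J$ primes of $\cP$ lying in $(D_0,2D_0]$ has $|\cD|\gg D_0h_J/L$. Put $\cE=\{Da:D\in\cD,\ a\in\cA\}$. Then
\begin{equation}\label{eq:folner}
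|\cE|\le4D_0Ah_{J+K}\ll AL|\cD|\Big(\frac{\log L}J\Big)^K.
\end{equation}
Each $E\in\cE$ has at most $\Delta:=(J+K)^K\le A$ representations as $Da$. We write $E\sim E'$ if $D=(E,E')$ lies in $\cD$ and $E/D,E'/D\in\cA$. Each $E$ is related in this way to $O(\Delta A)$ elements $E'$. The elements of $\cE$ are coprime to $n$ and to the primes of $\cQ$. Finally put $H=\exp(L^{1/2-\varepsilon/4})$, so that $D_0Q=H^{o(1)}$.

\emph{Lattices.} For a unit $c$ modulo $n$ let $\Gamma_c=\{(x_1,x_2)\in\ZZ^2:x_1\equiv cx_2\bmod n\}$. A \emph{lift} is a quadruple $(E,q,m,s)$ with $E\in\cE$ and $(q,m,s)$ a nondegenerate triple. Its vector $(Eqm,s)$ lies in exactly one $\Gamma_c$. For each $D\in\cD$, replace $a,a'$ by $Da,Da'$ in every pair counted by $W_3$. Since $(a,a')=1$, we can recover $D$ as $(E,E')$. Therefore $|\cD|W_3=\sum_cW(c)$, where
\begin{equation}\label{eq:Wc}
W(c)=\sum\alpha(m)\beta(s)\alpha(m')\beta(s')\,\kappa\Big(\frac{(Eqms'-E'q'm's)/n-Eq+E'q'}{(E,E')}\Big).
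\end{equation}
The sum is over pairs of lifts in $\Gamma_c$ with $E\sim E'$, $q\in\cQ_1$ and $q'\in\cQ_2$.

Recall that for a norm on $\RR^2$, a lattice with successive minima $\lambda_1\le\lambda_2$ has a \emph{reduced} basis, for which $\|u_1\be_1+u_2\be_2\|\asymp\max(|u_1|\lambda_1,|u_2|\lambda_2)$. Also $\lambda_1\lambda_2$ is comparable to the covolume divided by the area of the unit ball. We use the norm
\[ \|(x_1,x_2)\|=\max(|x_1|/M_0,|x_2|/S),\qquad M_0=16D_0QM.\]
The vector of a lift has norm at most $1$, and $\Gamma_c$ has $\lambda_1\lambda_2\asymp1/(D_0Q)$. We may assume that $\Gamma_c$ contains a lift $(E,q,m,s)$. If $(x_1,x_2)\in\Gamma_c$, then $(x_1,Ex_2)$ satisfies the congruence in \eqref{eq:deg}. Nondegeneracy thus gives $\lambda_1\gg P^{1/4}/(D_0Q)$, whence $\lambda_2\ll P^{-1/4}$.

Choose a reduced basis $\be_1,\be_2$ of $\Gamma_c$ with determinant $+n$. Choose powers of two $I_1,I_2\ge1$ with $I_1I_2\asymp D_0Q$ such that
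\begin{equation}\label{eq:norm}
|\bu|:=\max(|u_1|/I_1,|u_2|/I_2)\quad\text{satisfies}\quad|\bu|\le\|u_1\be_1+u_2\be_2\|\ll|\bu|.
\end{equation}
Let $\bb=(b_1,b_2)$ be the pair of first coordinates of $\be_1,\be_2$. Then $|b_i|\le M_0$, and $b_1,b_2$ are coprime because $(1,\overline c)\in\Gamma_c$.

\emph{The matrix.} The following definitions make sense for any $\bb\in\ZZ^2$ and any such $I_1,I_2$. For $d\ge1$ put
\[ \mathcal L_d=\{\bu\in\ZZ^2:d\mid\bb\cdot\bu\}.\]
Call $E\in\cE$ \emph{regular} if $\gcd(b_1,b_2,E)=1$ and $\mathcal L_E$ has no nonzero vector with $|\bu|\le P^{-4/5}$. An \emph{index} is a triple $(E,q,\bu)$ with $E$ regular, $q\in\cQ$, $\bu\in\mathcal L_E$ and $0<|\bu|\le1$. Let $T$ be the symmetric matrix on the indices with entries
\begin{equation}\label{eq:T}
\one_{E\sim E'}\,\kappa\Big(\frac{\det(\bu,\bu')-Eq+E'q'}{(E,E')}\Big).
\end{equation}
The argument is an integer, since $\bu,\bu'$ lie in the lattice $\mathcal L_{(E,E')}$ of covolume $(E,E')$. An index is \emph{selected} if $q\mid\bb\cdot\bu$ and $\bb\not\equiv0\bmod q$. Let $T_{\bb}$ be the submatrix of $T$ whose rows are the selected indices with $q\in\cQ_1$ and whose columns are those with $q\in\cQ_2$. In \S\ref{sec:matrix} we prove the following.

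\begin{lem}\label{lem:matrix}
Given $I_1,I_2$, the operator norm satisfies $\|T_{\bb}\|\ll L\Delta^{1/2}$ for all but $O(M_0^2H^{-11})$ integer points $\bb\in[-M_0,M_0]^2$.
\end{lem}

Return to $\Gamma_c$, and let $(E,q,m,s)$ be a lift in it. A nonzero $\bu\in\mathcal L_E$ corresponds to a vector $(Ex_1,x_2)\in\Gamma_c$ with $x_1s\equiv x_2qm\bmod n$, $x_1\ll|\bu|PM$ and $x_2\ll|\bu|S$. Hence $|\bu|\gg P^{-3/4}$, and $E$ is regular. Taking coordinates in the basis $\be_1,\be_2$ therefore maps the lifts in $\Gamma_c$ injectively to selected indices, and turns the kernel of \eqref{eq:Wc} into \eqref{eq:T}. It follows that $|W(c)|$ is at most $\|T_{\bb}\|$ times the number of lifts in $\Gamma_c$. There are at most $H$ indices, so also $|W(c)|\le H^2$.

There are at most $H$ choices of $(I_1,I_2)$. So the number $N$ of points $\bb$ that are exceptional for some choice is $O(M_0^2H^{-10})$. Given a primitive $\bb$, the second coordinates of $\be_1,\be_2$ satisfy $b_1y_2-b_2y_1=n$ and $|y_i|\le S$. This leaves $O(1+S/\max|b_i|)$ possibilities, and the basis determines $c$. The sum of $1/\max|b_i|$ over any $N$ nonzero integer points is $O(\sqrt N)$. Since $M_0\le HM$ and $M^2\le n$, the number of $c$ with an exceptional $\bb$ is
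\[ \ll N+S\sqrt N\ll nH^{-4}.\]
There are $O(|\cE|Pn)$ lifts in all. We conclude that
\[ |\cD|W_3\ll L\Delta^{1/2}|\cE|Pn+nH^{-2}.\]
By \eqref{eq:folner} this gives $W_3\ll QnL^2(\log L)^KJ^{-K/2}\ll QnL^{3-\varepsilon K/4}$.

\section{Proof of Lemma~\ref{lem:matrix}}\label{sec:matrix}
If $(E,q,\bu)$ is an index then $\bu\not\equiv0\bmod q$, for otherwise $\bu/q\in\mathcal L_E$ would contradict regularity. So the indices fall into \emph{cells}, a cell being specified by a prime $q$ and the line spanned by $\bu$ in $(\ZZ/q\ZZ)^2$. For each $q$ the selected indices form at most one cell. For cells $w,w'$ with different primes, let $T_{ww'}$ be the corresponding block of $T$. Let $T_w$ be the row of all these blocks for a given $w$.

\begin{lem}\label{lem:det}
For every $\bb$ we have $\|T\|\ll P$, $\|T_w\|^2\ll\Delta P$ and $\|T_{ww'}\|\ll1$.
\end{lem}
\begin{proof}
Let $E=Da$ be regular. Since $a\mathcal L_D\subseteq\mathcal L_E$, the lattice $\mathcal L_D$ has no nonzero vector with $|\bu|\le P^{-5/6}$. Using a reduced basis, we see that if a sublattice of $\mathcal L_D$ has covolume $d$, then each of its cosets has
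\begin{equation}\label{eq:count}
O(D_0Q/d+P^{5/6})
\end{equation}
points with $|\bu|\le1$.

We first bound $\|T\|$. Consider the block of $T$ belonging to a pair $E=Da$, $E'=Da'$ with $E\sim E'$. Its bilinear form at vectors $G,G'$ is
\[ \int_{\mathfrak m}\sum_{\bu,\bu'}e\Big(\xi\frac{\det(\bu,\bu')}D\Big)\Big(\sum_qG(q,\bu)e(-\xi aq)\Big)\Big(\sum_{q'}G'(q',\bu')e(\xi a'q')\Big)\,d\xi.\]
By Cauchy--Schwarz and Parseval, its norm is at most the supremum over $\xi\in\mathfrak m$ of the norm of the matrix $(e(\xi\det(\bu,\bu')/D))$, indexed by the points of $\mathcal L_D$ in the unit ball. In a reduced basis of $\mathcal L_D$ these points have coordinates $|i_1|\le N_1$ and $|i_2|\le N_2$, where $N_1N_2\asymp Q$ and $1\le N_2\le N_1\ll P^{5/6}$. Moreover $\det(\bu,\bu')/D=\pm(i_1i_2'-i_2i_1')$. So the matrix is a submatrix of the tensor product of $(e(\pm\xi i_1i_2))_{i_1,i_2}$ with its adjoint.

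By Dirichlet's theorem, each $\xi\in\mathfrak m$ is within $r^{-2}$ of a reduced fraction with denominator $R<r\le Q/R$. The norm of the tensor product is therefore
\[ \big\|(e(\xi i_1i_2))_{i_1,i_2}\big\|^2\ll\sum_{|h|\le2N_2}\min\Big(N_1,\frac1{\|\xi h\|_{\RR/\ZZ}}\Big)\ll\Big(\frac{N_2}r+1\Big)(N_1+r\log r)\ll\frac{QL}R.\]
Each $E$ is related to $O(\Delta A)$ elements $E'$, and $R\ge A^{10}$. Hence $\|T\|\ll\Delta AQL/R\ll P$.

For the other two bounds write $T=T^1-T^0$, according to $\kappa(t)=\one_{t=0}-\kappa_0(t)$. The entries of $T^0$ are $O(R^3/Q)$. By \eqref{eq:count}, a given $E'$ occurs in $O(P^{5/6})$ indices of any one cell, and in $O(P^2)$ indices in all. So the absolute row and column sums of $T^0_{ww'}$, and the absolute column sums of $T^0_w$, are $O(\Delta R^3P^{-1/6})$. The absolute row sums of $T^0_w$ are $O(\Delta R^3P)$. Schur's test gives $\|T^0_{ww'}\|\ll1$ and $\|T^0_w\|^2\ll P$.

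The matrix $T^1$ is the adjacency matrix of a graph. We claim that an index $(E,q,\bu)$ has at most one neighbour in any cell with prime $q'\ne q$. Suppose that $(E_1,q',\bu_1)$ and $(E_2,q',\bu_2)$ are neighbours in the same cell. Then
\begin{equation}\label{eq:nbr}
\det(\bu,\bu_i)=Eq-E_iq'\equiv Eq\not\equiv0\bmod q'\qquad(i=1,2).
\end{equation}
As $\bu_1$ and $\bu_2$ span the same line modulo $q'$, this forces $\bu_1\equiv\bu_2\bmod q'$. Put $a_i=E/(E,E_i)$. The vector $a_1a_2(\bu_1-\bu_2)/q'$ lies in $\mathcal L_E$ and has norm at most $8A^2/P$, so it vanishes by regularity. Thus $\bu_1=\bu_2$, and $E_1=E_2$ by \eqref{eq:nbr}. This proves the claim.

By symmetry, $T^1_{ww'}$ has at most one nonzero entry in each row and each column. Hence $\|T^1_{ww'}\|\le1$, and $\|T^1_w\|^2$ is at most the maximal degree of the graph. To bound the degree of $(E,q,\bu)$, choose $E=Da$ and $E'=Da'$ with $(a,a')=1$, in $O(\Delta A)$ ways. Then $\bu'\in\mathcal L_{E'}$ determines $q'$, and it must satisfy
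\[ \det(\bu,\bu')/D\equiv aq\bmod a'.\]
The left-hand side is a homomorphism $\mathcal L_{E'}\to\ZZ/a'\ZZ$, and the right-hand side is a unit. So the solutions, if there are any, form a coset of a lattice of covolume $Da'^2$. By \eqref{eq:count} there are $O(P/A)$ of them. The degree is therefore $O(\Delta P)$.
\end{proof}

We now take $\bb$ uniformly at random modulo the product of all elements of $\cE$ and $\cQ$. Condition on its residues modulo the elements of $\cE$; this fixes $T$. By the Chinese remainder theorem the selections for different primes $q$ are independent. Each cell is selected with probability $(q-1)/q^2\le1/P$.

We need the matrix Chernoff inequality \cite[Thm.~1.1]{Tropp} in the following form. Let $Z_1,Z_2,\ldots$ be finitely many independent positive semidefinite $d\times d$ matrices with $\|Z_i\|\le\sigma$ and $\|\sum_i\EE Z_i\|\le\mu$. Then
\[ \PP\Big(\Big\|\sum_iZ_i\Big\|>e^2\mu+\sigma L\Big)\le de^{-L}.\]
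We apply it in stages, as in the work of Rudelson and Vershynin \cite{RV} and Tropp \cite{Tropp08} on random submatrices. Let $G$ be a fixed matrix with at most $H$ rows, whose columns are divided into blocks $G_w$ indexed by cells. Let $\widetilde G$ consist of the selected blocks. Then $\widetilde G\widetilde G^*$ is a sum over $q$ of independent positive semidefinite matrices, and its mean is at most $GG^*/P$. So, outside an event of probability $He^{-L}$,
\begin{equation}\label{eq:select}
\|\widetilde G\|^2\le e^2\|G\|^2/P+L\max_w\|G_w\|^2.
\end{equation}
The same holds for a selection of rows.

Start from the part of $T$ with rows in $\cQ_1$ and columns in $\cQ_2$, and select the rows. Apply \eqref{eq:select} to the whole matrix and to each of its block columns. By Lemma~\ref{lem:det}, the resulting matrix has squared norm $O(L\Delta P)$, and its block columns have squared norm $O(\Delta+L)$. The selection of columns is independent of that of rows, so we may apply \eqref{eq:select} once more. We obtain
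\[ \|T_{\bb}\|^2\le C_1L^2\Delta\]
for a constant $C_1\ge1$, outside an event of probability $2H^2e^{-L}$. In any case $\|T_{\bb}\|\le H$. Put $\nu=\lceil12\log H\rceil$, so that $H^\nu=n^{o(1)}$. Then
\begin{equation}\label{eq:trace}
\EE\operatorname{tr}\big((T_{\bb}T_{\bb}^*)^\nu\big)\le2H(C_1L^2\Delta)^\nu.
\end{equation}

It remains to pass to $\bb\in[-M_0,M_0]^2$. Pad $T_{\bb}$ with zeros, so that it is indexed by all triples $(E,q,\bu)\in\cE\times\cQ\times\ZZ^2$ with $|\bu|\le1$. There are at most $H$ of these. Each entry is bounded by $1$ and depends only on $\bb$ modulo $Eq$ and modulo $E'q'$. So the trace in \eqref{eq:trace} is a sum of at most $H^{2\nu}$ functions of $\bb$, each bounded by $1$ and periodic with a period at most $H^{2\nu}$. Its average over the square therefore differs from its expectation by $O(H^{4\nu}/M_0)$. This is $o(1)$, since $M_0\ge n^{1/10}$. By Markov's inequality, the proportion of $\bb$ in the square with $\|T_{\bb}\|^2>eC_1L^2\Delta$ is $O(He^{-\nu})=O(H^{-11})$. This proves Lemma~\ref{lem:matrix}, and with it all the results of the introduction.

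\begin{thebibliography}{99}

\bibitem{Billingsley} P.~Billingsley, \emph{Convergence of probability measures}, 2nd ed., Wiley, 1999.

\bibitem{Davenport} H.~Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{DG} P.~Donnelly and G.~Grimmett, On the asymptotic distribution of large prime factors, \emph{J. London Math. Soc.} (2) 47 (1993), 395--404.

\bibitem{EH} P.~D.~T.~A. Elliott and H.~Halberstam, Some applications of Bombieri's theorem, \emph{Mathematika} 13 (1966), 196--203.\bibitem{Ford} K.~Ford, Poisson approximation of prime divisors of shifted primes, \emph{Int. Math. Res. Not.} (2025), no.~7.

\bibitem{GG} O.~Gorodetsky and L.~Grimmelt, On an Erd\H{o}s--Kac-type conjecture of Elliott, arXiv:2307.13585.

\bibitem{HR} H.~A. Helfgott and M.~Radziwi\l\l, Expansion, divisibility and parity, arXiv:2103.06853.

\bibitem{HLWW} G.~Hu, G.~L\"u, Z.~Wang and J.~Wu, On the higher-order Titchmarsh divisor problem, arXiv:2611.12756.

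\bibitem{Hughes} S.~D. Hughes, Two-point Chowla and multiplicative functions at shifted primes, arXiv:2612.15815.

\bibitem{Lichtman} J.~D. Lichtman, Improved bounds for the binary Chowla conjecture, arXiv:2611.28392.

\bibitem{LWW} G.~L\"u, Z.~Wang and J.~Wu, On the Hardy--Littlewood--Chowla conjecture, arXiv:2610.20242.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{Multiplicative number theory I. Classical theory}, Cambridge University Press, 2007.

\bibitem{OAIgraph} OpenAI, Weighted dilation graphs, smooth shifted primes and totient fibers, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{OAIPD} OpenAI, The Poisson--Dirichlet law for prime predecessors, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{OAIQRH} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 30 September 2026, \texttt{github.com/openai/math}.

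\bibitem{Pilatte} C.~Pilatte, Improved bounds for the two-point logarithmic Chowla conjecture, arXiv:2310.19357.

\bibitem{Pollack} P.~Pollack, Nonnegative multiplicative functions on sifted sets, and the square roots of $-1$ modulo shifted primes, \emph{Glasg. Math. J.} 62 (2020), 187--199.

\bibitem{RV} M.~Rudelson and R.~Vershynin, Sampling from large matrices: an approach through geometric functional analysis, \emph{J. ACM} 54 (2007), Art.~21.

\bibitem{Shiu} P.~Shiu, A Brun--Titchmarsh theorem for multiplicative functions, \emph{J. Reine Angew. Math.} 313 (1980), 161--170.

\bibitem{Tropp08} J.~A. Tropp, Norms of random submatrices and sparse approximation, \emph{C. R. Math. Acad. Sci. Paris} 346 (2008), 1271--1274.

\bibitem{Tropp} J.~A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012), 389--434.

\bibitem{Walsh} M.~N. Walsh, Shifted convolutions of divisor functions, arXiv:2610.40439.

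\end{thebibliography}

\end{document}
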